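\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Sine universality for polynomials in random matrices]
{Sine universality for polynomials in Haar unitary or Gaussian matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
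We determine the local eigenvalue statistics of every self-adjoint polynomial, with matrix coefficients, in independent Haar unitary matrices or in independent GUE matrices. At each fixed energy outside a finite set, the rescaled eigenvalues converge to a finite superposition of independent sine processes, each counted with an integer multiplicity. These processes come from an exact factorization of the characteristic polynomial. When it is irreducible, the limit is a single sine process. This is the case for every scalar polynomial in GUE matrices which is not of the form $f(Q)$ with $\deg f\geq 2$. The main step is an equidistribution property of approximate eigenvectors on a tree. Strong convergence transfers it to all the eigenvectors of the random matrix near the given energy, and it then reduces the Schwinger--Dyson equations to scalar loop equations.
\end{abstract}

\maketitle

\section{Introduction}

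In \cite{BNN}, Bourgade, Najnudel and Nikeghbali couple the Haar measures of all the unitary groups by means of virtual isometries, a counterpart of the virtual permutations of \cite{KOV}. They show by a probabilistic argument that the eigenangles close to zero, multiplied by the dimension, converge almost surely to a sine process. Here and below, the {\it sine process of intensity $\rho$} is the determinantal point process on $\RR$ with kernel
$$(y,y')\mapsto\frac{\sin(\pi\rho(y-y'))}{\pi(y-y')}.$$
The identification of the limit rests on the explicit law of the eigenvalues of one Haar matrix.

In general no such law is available once several matrices are combined, and it is already noted in \cite{BNN} that a product of two virtual isometries need not be one. Let $X_1,\dots,X_r$ be the $N$-th terms of independent Haar virtual isometries, let $P$ be a self-adjoint noncommutative polynomial with $d\times d$ matrix coefficients, and consider
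$$H=P(X_1,\dots,X_r,X_1^*,\dots,X_r^*).$$
One may also take for the $X_i$ independent matrices from the Gaussian unitary ensemble (GUE). The macroscopic spectrum of $H$ is well understood. Voiculescu \cite{Voi} identified the limiting eigenvalue distribution, whose Stieltjes transform is algebraic \cite{SS}. Haagerup and Thorbj{\o}rnsen \cite{HT} and Collins and Male \cite{CM} proved {\it strong convergence}, that is, convergence of the norms of all polynomials. Chen, Garza-Vargas and van Handel \cite{CGV} gave it a sharp quantitative form.

Much less is known at the scale $1/N$ of the eigenvalue spacing. The sine process was obtained by Figalli and Guionnet \cite{FG} for small polynomial perturbations of one GUE matrix, and by Che and Landon \cite{CL} for sums $A+UBU^*$. Ajanki, Erd\H{o}s and Kr\"uger \cite{AEK} treated correlated matrices whose covariance is nondegenerate, a condition which fails for the linearization of a polynomial. Local laws, which stop above the scale $1/N$, are due to Anderson \cite{And15} for the anticommutator and to Erd\H{o}s, Kr\"uger and Nemish \cite{EKN} for polynomials satisfying a stability condition. Recently, Bourgade and Huang \cite{BH} showed that the sine process is characterized by a hierarchy of scalar loop equations. The loop equations of a polynomial model are not scalar: they couple the resolvent of $H$ to other polynomials in the $X_i$, and so they involve the eigenvectors.

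One cannot expect a single sine process in general. An eigenvalue of $U+U^*$ near $2\cos\theta$ comes from an eigenangle of $U$ near $\theta$ or near $-\theta$, and all the eigenvalues of $H\oplus H$ are double. The purpose of this article is to prove that superposition and multiplicity are the only things which can happen. We obtain the following results (Theorem \ref{main} and Proposition \ref{single}).
\begin{itemize}
\item For {\it every} self-adjoint $P$, and every energy $E$ outside a finite set, the points $N(\lambda-E)$, where $\lambda$ runs over the eigenvalues of $H$, converge in law to a finite superposition of independent sine processes with integer multiplicities.
\item If $\det(P(X)-E)$ is irreducible as a function of the entries of $X$, there is only one process and it is simple.
\item In the Gaussian case, this holds for all scalar polynomials which are not of the form $f(Q)$ with $\deg f\geq2$, for example $X_1X_2+X_2X_1$, $i(X_1X_2-X_2X_1)$ and $X_1^2+X_2^2$. In the unitary case, one gets a single sine process for the adjacency matrix of any finite connected graph of minimal degree at least three, twisted by Haar matrices.
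\end{itemize}
No smallness, nondegeneracy or stability is assumed, and there is no averaging in the energy.

Besides classical facts, the proof of Theorem \ref{main} uses the theorems of \cite{CGV} and \cite{BH}, which are stated below. Several of its ingredients have precedents. The determinant identity of Section \ref{factors} is a matrix Ihara--Bass formula, of the kind used by Bordenave and Collins \cite{BC}. The functions on the tree which appear in Section \ref{equi} are approximate versions of the multiplicative functions of Fig\`a-Talamanca and Steger \cite{FTS} and of Kuhn and Steger \cite{KS}. Quantum ergodicity for related operators is studied in \cite{BLS}. The use of loop equations to get moment bounds follows \cite{BMP} and \cite{BH}. What seems to be new is the operator norm form of equidistribution, and its use to close the loop equations separately for each factor of the characteristic polynomial.

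In Section \ref{factors}, we factorize the characteristic polynomial of $H$ near a given energy. In Section \ref{equi}, we prove that the null vectors of each factor are equidistributed, first on the tree and then for the random matrices. In Section \ref{conv}, we deduce the convergence of the rescaled eigenvalues.

\section{The factors of the characteristic polynomial}\label{factors}

We treat two models together.
\begin{itemize}
\item[(U)] $X_1,\dots,X_r$ are independent Haar matrices in $U(N)$. The alphabet is $S=\{1,\dots,r,\bar1,\dots,\bar r\}$, with its obvious involution, and $X_{\bar s}=X_s^*$.
\item[(G)] $X_1,\dots,X_r$ are independent hermitian matrices with density proportional to $e^{-N\Tr X^2/2}$. The alphabet is $S=\{1,\dots,r\}$, and $\bar s=s$.
\end{itemize}
A {\it real point} of size $n$ is a family of $r$ unitary, respectively hermitian, $n\times n$ matrices. A {\it complex point} is a family of invertible matrices (with $X_{\bar s}=X_s^{-1}$), respectively of arbitrary matrices. A {\it polynomial} is a noncommutative polynomial in the letters of $S$, with possibly rectangular matrix coefficients.

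Let $S^*$ be the set of all words. The set $\W$ of {\it allowed} words is $S^*$ in model (G), and the set of words without a factor $s\bar s$ in model (U). On $\ell^2(\W)$, let $\ell_s\delta_w=\delta_{sw}$ if $sw\in\W$, and $\ell_s\delta_w=0$ otherwise. Then
\begin{equation}\label{rel}
\ell_s^*\ell_t=0\quad(s\neq t),\qquad \ell_s^*\ell_s=1\ \text{ in (G)},\qquad \ell_s^*\ell_s=1-\ell_{\bar s}\ell_{\bar s}^*\ \text{ in (U)}.
\end{equation}
The operators $x_s=\ell_s+\ell_{\bar s}^*$ are free Haar unitaries in (U), and free semicircular elements in (G). The vector $\delta_\emptyset$ defines a faithful trace on the von Neumann algebra which they generate. We denote by $\tau$ its tensor product with the unnormalized trace on the coefficients, and we put $\|A\|_2^2=\tau(A^*A)$. We write $A$ for $A(x)$ or $A(X)$ when the context is clear.

By \cite{Voi}, $N^{-1}\Tr A(X)\to\tau(A(x))$ in probability for every square polynomial $A$. We say that an event is {\it overwhelming} if its complement has probability $O(N^{-k})$ for all $k$. By the main theorems of \cite{CGV}, in both models,
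\begin{equation}\label{strong}
\|A(X)\|\leq(1+N^{-1/3})\,\|A(x)\|
\end{equation}
on an overwhelming event, and the bound on the probability depends only on the degree and the size of $A$. All estimates involving $X$ will be made on the overwhelming event $\max_i\|X_i\|\leq3$.

A {\it system} is a family $M=(M_s)_{s\in S}$ of square matrices of the same size. It is {\it irreducible} if the $M_s$ have no nontrivial common invariant subspace. For a word $w=s_k\cdots s_1$ we put $M_w=M_{s_k}\cdots M_{s_1}$. We also put
$$M^\dagger_s=M_{\bar s}^*,\qquad \Phi_{M,M'}(\Gamma)=\sum_s M_s\Gamma (M'_s)^*,$$
and we denote by $\varrho(M)$ the spectral radius of $\Phi_{M,M}$. Then $\varrho(M^\dagger)=\varrho(M)$, and $\varrho(M)<1$ if and only if $\sum_{w\in S^*}\|M_w\|^2<\infty$. In model (U), a system is {\it admissible} if $M_sM_{\bar s}=0$ for all $s$. In model (G), every system is admissible. To an admissible system we attach the polynomial
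$$\K[M]=1+\sum_sM_sM_{\bar s}-\sum_sM_sx_s.$$
One has $\K[M]^*=\K[M^\dagger]$, and by \eqref{rel},
\begin{equation}\label{WH}
\K[M](x)=\Big(1-\sum_tM_{\bar t}\,\ell_t^*\Big)\Big(1-\sum_tM_t\,\ell_t\Big).
\end{equation}

From now on, $P$ is a fixed self-adjoint polynomial, $H=P(X)$, and $R(z)=(P-z)^{-1}$.

\begin{prop}\label{pencil}
There is an admissible system $K(z)$, holomorphic and algebraic in the half-plane $\Im z>0$, such that $\varrho(K(z))<1$ and
$$\det\K[K(z)](X)=c(z)^n\det(P(X)-z)$$
at every complex point $X$ of size $n$. The function $c$ is algebraic and does not vanish. The inverse of $\K[K(z)]$ is a finite sum
\begin{equation}\label{form}
\sum_lc_l(z)\,C_lR(z)C_l'+\sum_l\tilde c_l(z)\,\tilde C_l,
\end{equation}
where $c_l,\tilde c_l$ are algebraic functions and $C_l,C'_l,\tilde C_l$ are polynomials. For every polynomial $A$, the function $\tau(AR(z))$ is a polynomial in finitely many algebraic functions which do not depend on $A$.
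\end{prop}

\begin{proof}
The self-adjoint linearization trick \cite{And13} gives a polynomial $L=a_0+\sum_sa_sx_s$, with $a_0^*=a_0$ and $a_s^*=a_{\bar s}$, and a block decomposition in which $L_{22}$ has a polynomial inverse in the free algebra and $P=L_{11}-L_{12}L_{22}^{-1}L_{21}$. If $P$ has degree one, we take $L=P$. Let $J$ be the projection on the first block. By the Schur complement formula, $L-zJ$ is invertible for $z\notin\RR$ whenever the letters $s,\bar s$ are replaced by mutually adjoint bounded operators. Its inverse has the form \eqref{form}. At a complex point of size $n$, its determinant is $\det(P-z)$ times the $n$-th power of a nonzero constant.

Consider $\W$ as a tree in which $tw$ is a child of $w$. Then $L(x)$ is a nearest neighbour operator whose $(tw,w)$ block is $a_t$. Let $m(z)$ be the root block of $(L(x)-zJ)^{-1}$. Let $\gamma_s(z)$ be the same object for the compression to the subtree rooted at $s$, and let $\zeta_s=-\gamma_sa_s$. Taking Schur complements,
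\begin{equation}\label{cavity}
\gamma_s^{-1}=a_0-zJ-\sum_{t:\,ts\in\W}a_t^*\gamma_ta_t,\qquad m^{-1}=a_0-zJ-\sum_ta_t^*\gamma_ta_t,
\end{equation}
and the $(w,\emptyset)$ block of $(L(x)-zJ)^{-1}$ is $\zeta_wm$. Hence $\sum_{w\in\W}\|\zeta_w\|^2<\infty$, and $\tau(AR(z))$ is a polynomial in the entries of $m$ and of the $\gamma_s$.

Suppose that $(\dot\gamma_s)$ solves the linearization of the first equation in \eqref{cavity}, with $z$ fixed. Then $\Sigma_s=a_s^*\dot\gamma_sa_s$ satisfies
$$\Sigma_s=\zeta_s(\bar z)^*\Big(\sum_{t:\,ts\in\W}\Sigma_t\Big)\zeta_s(z).$$
Iterating and using the Cauchy--Schwarz inequality, we get $\Sigma=0$, and then $\dot\gamma=0$. Thus $\gamma(z)$ is a nondegenerate solution of a polynomial system, so it is an algebraic function of $z$.

Let $K_t$ act on families of vectors $\xi=(\xi_s)_{s\in S}$ by
$$(K_t\xi)_t=\zeta_t\sum_{s:\,ts\in\W}\xi_s,\qquad (K_t\xi)_s=0\quad(s\neq t).$$
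Then $K_w=0$ unless $w\in\W$, and the nonzero blocks of $K_w$ are equal to $\zeta_w$. So $K$ is admissible and $\varrho(K)<1$.

Let $y$ be the column of the polynomials $y_s=-ma_s(x_s+\gamma_{\bar s}a_{\bar s})$, and let $e\xi=\sum_s\xi_s$. By \eqref{cavity}, $1-ey=m(L-zJ)$. In model (G), we have $\gamma_s=m$, $y_s=\zeta_sx_s-\zeta_s^2$ and $\K[K]=1-ye$. In model (U), \eqref{cavity} gives $\gamma_sm^{-1}=1-\zeta_s\zeta_{\bar s}$. Therefore
$$y_s=(1-\zeta_s\zeta_{\bar s})^{-1}(\zeta_sx_s-\zeta_s\zeta_{\bar s}),\qquad y_s+\zeta_sx_sy_{\bar s}=\zeta_sx_s.$$
This shows that $\K[K]=D(1-ye)$, where $(D\xi)_s=\xi_s+\zeta_sx_s\xi_{\bar s}$. The matrix $D$ consists of $2\times2$ blocks whose Schur complements $1-\zeta_s\zeta_{\bar s}$ are invertible and do not depend on $x$. We conclude with the identities $\det(1-ye)=\det(1-ey)$ and $(1-ye)^{-1}=1+y(1-ey)^{-1}e$.
\end{proof}

The factors of the characteristic polynomial are obtained by putting $K(z)$ in block triangular form.

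\begin{prop}\label{blocks}
For every real $E$ outside a finite set, there are $\eta_1>0$, finitely many admissible systems $M^j(z)$, holomorphic for $|z-E|<3\eta_1$, and integers $d_j\geq1$, with the following properties. We put $\K_j(z)=\K[M^j(z)]$.
\begin{enumerate}
\item At every complex point of size $n$,
\begin{equation}\label{product}
c(z)^n\det(P(X)-z)=\prod_j\det\K_j(z)^{d_j},
\end{equation}
with $c$ holomorphic and nonzero. For $z\notin\RR$, at $x$ and at every real point, $R_j(z):=\K_j(z)^{-1}$ exists and has the form \eqref{form}, with coefficients holomorphic in the disc.
\item The systems $M^j(E)$ are irreducible and pairwise nonsimilar. One has $\varrho(M^j(z))<1$ for $\Im z>0$, and hence $\varrho(M^j(E))\leq1$.
\item For all $j,j'$, the number $1$ is not an eigenvalue of $\Phi_{M^j(E),M^{j'}(E)^\dagger}$.
\item For every polynomial $A$, the measure $B\mapsto\tau(A\one_B(P(x)))$ has an analytic density on $(E-3\eta_1,E+3\eta_1)$.
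\end{enumerate}
\end{prop}

\begin{proof}
Take a composition series of $K$ over an algebraic closure of $\CC(z)$. Choose the basis so that isomorphic factors are given by the same matrices. Let $M^j$ be the distinct diagonal blocks and $d_j$ their multiplicities. By the theorems of Burnside and Wedderburn, the words in $\bigoplus_jM^j$ span the direct sum of the full matrix algebras. This is expressed by the nonvanishing of a determinant. The function $\det(1-\Phi_{K(z),K(z)^\dagger})$ is also algebraic. It does not vanish for $\Im z>0$, since the powers of this map tend to zero by the Cauchy--Schwarz inequality.

All these data lie in a finite extension of $\CC(z)$. We exclude its ramification points, the poles of the entries, and the zeros of the two determinants above and of the determinants of $m$, of the $\gamma_s$ and of the change of basis. At any other real $E$, the functions $\gamma_s$ continue holomorphically from the upper half-plane, and we can choose compatible holomorphic branches of the other data. The identities of Proposition \ref{pencil} persist in a disc around $E$.

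The four statements follow. For the inverse in (1), note that in a finite von Neumann algebra, the diagonal blocks of an invertible block triangular matrix are invertible. Their inverses are the diagonal blocks of its inverse.
\end{proof}

Let $I=[E-2\eta_1,E+2\eta_1]$ and $|z-E|\leq\eta_1$. In the expression \eqref{form} of $R_j$, we isolate the part which comes from the spectrum in $I$:
\begin{equation}\label{split}
R_j(z)=\sum_lC_l\,(c_l\one_I)(P)R(z)\,C_l'+R_j^0(z).
\end{equation}
The functions $y\mapsto(c_l(z)-(c_l\one_I)(y))/(y-z)$ are bounded. Hence $R_j^0(z)$ is holomorphic in $z$ and bounded in norm, both at $x$ and at $X$. At $X$, the sum in \eqref{split} is equal to
$$\sum_{\lambda\in I}\frac{\Pi_{j,\lambda}}{\lambda-z},\qquad \Pi_{j,\lambda}=\sum_lc_l(\lambda)\,C_l\one_{\{\lambda\}}(H)C_l',$$
where $\lambda$ runs over the distinct eigenvalues of $H$, and $\|\Pi_{j,\lambda}\|\leq C$. Expanding $\K_jR_j=R_j\K_j=1$ at $z=\lambda$, we find
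\begin{equation}\label{residue}
\K_j(\lambda)\Pi_{j,\lambda}=\Pi_{j,\lambda}\K_j(\lambda)=0,\qquad -\Pi_{j,\lambda}\K_j'(\lambda)\Pi_{j,\lambda}=\Pi_{j,\lambda}.
\end{equation}
Consequently, the order $n_j(\lambda)$ of $\lambda$ as a zero of $\det\K_j$ is
$$n_j(\lambda)=-\Tr(\K_j'(\lambda)\Pi_{j,\lambda})=\rank\Pi_{j,\lambda}.$$
By \eqref{product}, the multiplicity of $\lambda$ as an eigenvalue of $H$ is $\sum_jd_jn_j(\lambda)$.

Voiculescu's theorem and Proposition \ref{blocks}(4) give analytic functions $\rho_{j,A}$ and $\rho_j\geq0$ on $I$ such that, weakly in probability,
$$\frac1N\sum_{\lambda\in I}\Tr(A\Pi_{j,\lambda})\delta_\lambda\to\rho_{j,A}(y)\,dy,\qquad \frac1N\sum_{\lambda\in I}n_j(\lambda)\delta_\lambda\to\rho_j(y)\,dy.$$
At $x$, we have
\begin{equation}\label{limit}
\tau(AR_j(z))=\int_I\frac{\rho_{j,A}(y)}{y-z}\,dy+\tau(AR^0_j(z)).
\end{equation}
The density of the spectral measure of $P(x)$ with respect to $\tau$ is $\rho=\sum_jd_j\rho_j$.

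We exclude two more finite sets of energies. First, the $\rho_j$ are branches of finitely many algebraic functions which do not depend on $E$, so they have finitely many isolated zeros in all. The second set comes from the following standard compression argument.

\begin{prop}\label{model}
Let $X$ be a real point of size $N$, let $\psi\in\CC^q\otimes\CC^N$, and let $k\geq1$. There is a subspace $V\subset\CC^N$, of dimension at most $q\sum_{i\leq k}|S|^i$, and a real point $X'$ acting on $V$, such that $\psi\in\CC^q\otimes V$, $\|X_i'\|\leq\|X_i\|$, and $A(X')\psi=A(X)\psi$ whenever $\deg A\leq k$.
\end{prop}

\begin{proof}
Let $V_k$ be spanned by the images of the $q$ components of $\psi$ under the words of length at most $k$, and take $V=V_k$. In model (G), compress $X_i$ to $V$. In model (U), extend the isometry $X_i:V_{k-1}+X_i^*V_{k-1}\to X_iV_{k-1}+V_{k-1}$ to a unitary operator on $V$.
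\end{proof}

Let $n_0$ be this bound on the dimension for $q=d$ and $k=\max(\deg P,1)$. For $n\leq n_0$, consider the function $(X,\psi)\mapsto\langle\psi,P(X)\psi\rangle$ on the manifold of real points of size $n$ and unit vectors. By the semialgebraic Sard theorem \cite{BCR}, it has finitely many critical values.

\begin{defn}
An energy $E$ is {\it regular} if Proposition \ref{blocks} applies to it, if it is not an isolated zero of some $\rho_j$, and if it is not one of these critical values. An index $j$ is {\it active} if $\rho_j(E)>0$. In this case we put
$$T_j=-\K_j'(E),\qquad \omega_j(A)=\rho_{j,A}(E)/\rho_j(E),$$
so that $\omega_j$ is linear and $\omega_j(T_j)=1$.
\end{defn}

All but finitely many energies are regular, and from now on we fix one. The inactive indices do not contribute to the spectrum near $E$.

\begin{prop}\label{inactive}
If $j$ is not active, then on an overwhelming event, $\det\K_j(z)$ has no zero in a fixed neighbourhood of $E$.
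\end{prop}

\begin{proof}
The function $\rho_j$ vanishes on $I$. Since $|\Tr(A\Pi_{j,\lambda})|\leq Cn_j(\lambda)$, so do all the $\rho_{j,A}$. By \eqref{limit}, $R_j(z)=R^0_j(z)$ at $x$, and so $\K_j(E)(x)$ is invertible. Applying \eqref{strong} to $C-\K_j(E)^*\K_j(E)$, with $C$ large, gives a lower bound for the smallest singular value of $\K_j(E)(X)$.
\end{proof}

\section{Equidistribution of the null vectors}\label{equi}

We begin with a known consequence of the Perron--Frobenius theory of positive maps \cite{EH}, and we include its short proof.

\begin{prop}\label{PF}
Let $M,M'$ be irreducible systems with $\varrho(M),\varrho(M')\leq1$. Then $M$ is similar to a system $B$ with $\sum_sB_s^*B_s\leq1$. The algebraic multiplicity of $1$ as an eigenvalue of $\Phi_{M,M'}$ is at most one, and it is zero if $M$ and $M'$ are not similar.
\end{prop}

\begin{proof}
There is a nonzero $Y\geq0$ such that $\sum M_s^*YM_s=\varrho(M)Y$. Its kernel is invariant, so $Y$ is invertible, and we can take $B=Y^{1/2}MY^{-1/2}$.

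Assume that both systems are normalized in this way. The adjoint map $Y\mapsto\sum M_s^*YM'_s$ is a contraction for the operator norm, so its eigenvalue $1$ is semisimple. Let $Y$ be a fixed point of norm one, and let $\|Y\xi\|=\|\xi\|=1$. Equality holds in
$$1=\sum_s\langle M_sY\xi,YM'_s\xi\rangle\leq1.$$
This forces $M_sY\xi=YM_s'\xi$ and $\|YM_s'\xi\|=\|M_s'\xi\|$. So $\ker(1-Y^*Y)$ is invariant under $M'$, it is the whole space, and $M_sY=YM_s'$. Schur's lemma ends the proof.
\end{proof}

We extend functions on $\W$ by zero to $S^*$, and we define $\sigma_tv(w)=v(tw)$ on $\ell^2(S^*)$. Then $\sigma_t\sigma_s^*=\one_{s=t}$, and $\sigma_t$ coincides with $\ell_t^*$ on $\ell^2(\W)$. The next statement shows that an approximate null vector, completed by a few auxiliary components, is approximately multiplicative along the tree.

\begin{prop}\label{outgoing}
Let $M$ be one of the systems $M^j(E)$, $M^j(E)^\dagger$. For a square-summable vector-valued function $v$ on $\W$, put $g=v-\sum_tM_t\ell_tv$, let $g_s$ be the restriction of $g$ to the words beginning with $s$, and let $\mathbf v=(v,(g_s)_{s\in S},g)$. There is a block upper triangular system $\mathbf M$, with diagonal blocks $M$, $0$ and a system similar to $M^\dagger$, with the following property. If $\|v\|\leq1$ and $\|\K[M]v\|\leq\epsilon$, then
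$$\|\sigma_t\mathbf v-\mathbf M_t\mathbf v\|\leq C\sqrt\epsilon\quad(t\in S),\qquad |\mathbf v(\emptyset)|\leq C\sqrt\epsilon.$$
\end{prop}

\begin{proof}
We may assume $0<\epsilon\leq\eta_1$. By \eqref{WH}, $g=\sum_t(M_t^\dagger)^*\sigma_tg+O(\epsilon)$. Let $B=\Theta M^\dagger\Theta^{-1}$ satisfy $\sum B_t^*B_t\leq1$, and put $g'=(\Theta^*)^{-1}g$. The operator $Z=\sum_tB_t^*\sigma_t$ is a contraction, because $ZZ^*=\sum B_t^*B_t$, and $Zg'=g'+O(\epsilon)$. Hence
$$\|Z^*g'-g'\|^2\leq2\|g'\|^2-2\Re\langle g',Zg'\rangle=O(\epsilon).$$
Since $\sigma_tZ^*=B_t$, this gives $\sigma_tg'=B_tg'+O(\sqrt\epsilon)$. Thus
$$\sigma_tg=\tilde M_tg+O(\sqrt\epsilon)$$
for a system $\tilde M$ similar to $M^\dagger$.

Next, $\sigma_tg_s=\one_{s=t}\,\sigma_tg$, and $v(tw)=M_tv(w)+g(tw)$ whenever $tw\in\W$. In model (G), this means $\sigma_tv=M_tv+\sigma_tg$. In model (U), if $w$ begins with $\bar t$, then $M_tv(w)=M_tg(w)$ by admissibility. So in this model,
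$$\sigma_tv=M_tv-M_tg_{\bar t}+\sigma_tg$$
on all of $S^*$. These relations define $\mathbf M$.

Finally, $\tau(R(E+i\eta))$ is bounded for small $\eta>0$, so \eqref{form} implies
\begin{equation}\label{ward}
\|R_j(E\pm i\eta)\|_2^2\leq C/\eta.
\end{equation}
If $M=M^j(E)$, write $v=R_j(z)\K_j(z)v$ with $z=E+i\epsilon$. Then $|v(\emptyset)|\leq\|R_j(z)\|_2\,\|\K_j(z)v\|\leq C\sqrt\epsilon$. If $M=M^j(E)^\dagger$, use the adjoint operators. Since $\mathbf v(\emptyset)=(v(\emptyset),0,v(\emptyset))$, the proof is complete.
\end{proof}

The following result is the heart of the argument.

\begin{prop}\label{tree}
Let $j,j'$ be active, and let $A$ be a polynomial of the appropriate size, evaluated at $x$. Let $u,v$ have norm at most one, with $\|\K_j(E)^*u\|\leq\epsilon$ and $\|\K_{j'}(E)v\|\leq\epsilon$. Then
$$\langle u,Av\rangle=\begin{cases}\omega_j(A)\langle u,T_jv\rangle+O(\sqrt\epsilon)&\text{if }j=j',\\ O(\sqrt\epsilon)&\text{if }j\neq j'.\end{cases}$$
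If $j\neq j'$, the same holds when $\K_{j'}(E)$ is replaced by its adjoint.
\end{prop}

\begin{proof}
Proposition \ref{outgoing} gives functions $\mathbf v,\mathbf u$ and systems $\mathbf M,\mathbf M'$. Consider the matrix
$$\Gamma=\sum_{w\in S^*}\mathbf v(w)\mathbf u(w)^*.$$
Splitting the sum according to the first letter of $w$, we get $\Gamma=\Phi_{\mathbf M,\mathbf M'}(\Gamma)+O(\sqrt\epsilon)$. So $\Gamma$ is at distance $O(\sqrt\epsilon)$ from the space $\mathcal F$ of fixed points of $\Phi_{\mathbf M,\mathbf M'}$.

By \eqref{rel}, $A$ is a finite sum of operators $c\,\ell_a\ell_b^*$, where $a,b$ are words and $c$ is a matrix. Moreover,
$$\langle u,c\,\ell_a\ell_b^*v\rangle=\sum_w\langle u(aw),c\,v(bw)\rangle.$$
Applying Proposition \ref{outgoing} again, we obtain a linear form $\Lambda_A$, independent of $u$ and $v$, such that
$$\langle u,Av\rangle=\Lambda_A(\Gamma)+O(\sqrt\epsilon).$$

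The map $\Phi_{\mathbf M,\mathbf M'}$ is block triangular. Its nonzero diagonal blocks correspond, up to similarity, to the following four pairs of systems at $E$:
$$(M^{j'},M^{j\dagger}),\quad(M^{j'\dagger},M^j),\quad(M^{j'},M^j),\quad(M^{j'\dagger},M^{j\dagger}).$$
This list does not change if $\K_{j'}(E)$ is replaced by its adjoint. The first two blocks do not have the eigenvalue $1$, by Proposition \ref{blocks}(3). Proposition \ref{PF} applies to the last two. Hence $\mathcal F=0$ if $j\neq j'$, which settles this case, and $\dim\mathcal F\leq2$ if $j=j'$.

For $j=j'$, we construct a basis of $\mathcal F$. Let $(e_a)$ be the canonical basis of the coefficient space and $\xi_a=e_a\otimes\delta_\emptyset$. For $z=E\pm i\eta$, put
$$v_a=\sqrt\eta\,R_j(z)T_j\xi_a,\qquad u_a=\sqrt\eta\,R_j(\bar z)^*\xi_a.$$
These vectors are bounded by \eqref{ward}, and they are approximate null vectors with $\epsilon=O(\sqrt\eta)$. Let $\Gamma^\pm\in\mathcal F$ be a limit point, as $\eta\to0$, of the sum over $a$ of the corresponding matrices $\Gamma$. The resolvent identity reads
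$$R_j(z)-R_j(\bar z)=(z-\bar z)R_j(z)(T_j+O(\eta))R_j(\bar z).$$
Since $\tau$ is a trace, \eqref{limit} and \eqref{ward} give, for both signs,
\begin{equation}\label{same}
\Lambda_A(\Gamma^\pm)=\lim_{\eta\to0}\eta\,\tau\big(AR_j(z)T_jR_j(\bar z)\big)=\pi\rho_{j,A}(E).
\end{equation}
In particular, $\Lambda_{T_j}(\Gamma^\pm)=\pi\rho_j(E)\neq0$.

We claim that $\Gamma^+\neq\Gamma^-$. For $z=E+i\eta$ we have $\varrho(M^j(z))<1$, so both factors in \eqref{WH} are invertible, and
$$\Big(1-\sum_tM^j_t(z)\ell_t\Big)v_a=\sqrt\eta\,\sum_{k\geq0}\Big(\sum_tM^j_{\bar t}(z)\ell_t^*\Big)^kT_j\xi_a.$$
The last sum has at most two nonzero terms, because $T_j\xi_a$ is supported on words of length at most one. So the auxiliary components of $\mathbf v_a$ tend to zero, and the corresponding rows of $\Gamma^+$ vanish. For $z=E-i\eta$, the operator $R_j(\bar z)^*$ is the inverse of $\K[M^j(E+i\eta)^\dagger]$. The same argument then shows that the columns of $\Gamma^-$ corresponding to the auxiliary components of $\mathbf u$ vanish.

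If $\Gamma^+$ and $\Gamma^-$ were equal, their only nonzero block would be the $(v,u)$ block. This block would be a nonzero fixed point of $\Phi_{M^j(E),M^j(E)^\dagger}$, contrary to Proposition \ref{blocks}(3).

The matrices $\Gamma^\pm$ are distinct and give the same nonzero value to $\Lambda_{T_j}$, so they form a basis of $\mathcal F$. By \eqref{same}, $\Lambda_A=\omega_j(A)\Lambda_{T_j}$ on $\mathcal F$, and the result follows.
\end{proof}

Proposition \ref{tree} amounts to a family of polynomial inequalities, so it can be transferred to the random matrices.

\begin{prop}\label{QUE}
Let $j,j'$ be active and let $A$ be a polynomial of the appropriate size. On an overwhelming event, the following holds for all eigenvalues $\lambda,\lambda'\in I$ of $H$, with $\delta=N^{-1/12}+|\lambda-E|^{1/2}+|\lambda'-E|^{1/2}$. In operator norm,
\begin{equation}\label{que1}
\Pi_{j,\lambda}A\,\Pi_{j',\lambda'}=\one_{j=j',\,\lambda=\lambda'}\;\omega_j(A)\Pi_{j,\lambda}+O(\delta).
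\end{equation}
If $j\neq j'$, one also has $\Pi_{j,\lambda}A\,\Pi_{j',\lambda'}^*=O(\delta)$. Finally,
\begin{equation}\label{que2}
\Tr(A\Pi_{j,\lambda})=n_j(\lambda)\big(\omega_j(A)+O(N^{-1/12}+|\lambda-E|^{1/2})\big).
\end{equation}
\end{prop}

\begin{proof}
Let $\tilde A=A-\omega_j(A)T_j$ if $j=j'$, and $\tilde A=A$ otherwise. Put
$$\mathbf A=\begin{pmatrix}0&\tilde A\\ \tilde A^*&0\end{pmatrix},\qquad \mathbf K=\K_j(E)^*\oplus\K_{j'}(E).$$
Since $\sqrt\epsilon\leq\theta+\theta^{-3}\epsilon^2$ for all $\theta>0$, Proposition \ref{tree} gives the operator inequality
$$\mathbf A-C\theta^{-3}\mathbf K^*\mathbf K\leq C\theta$$
at $x$. For $\theta\leq1$, add a constant of order $\theta^{-3}$ to make the left side positive, and apply \eqref{strong}. The inequality then holds at $X$, with an extra term $O(\theta^{-3}N^{-1/3})$ on the right. This term is $O(\theta)$ if $\theta\geq N^{-1/12}$. We take a union bound over the dyadic $\theta\in[N^{-1/12},1]$.

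By \eqref{residue}, unit vectors $u,v$ in the ranges of $\Pi_{j,\lambda}^*$ and $\Pi_{j',\lambda'}$ satisfy $\|\mathbf K(u,v)\|\leq C\delta^2$. Choosing $\theta$ of order $\delta$, we get $\Pi_{j,\lambda}\tilde A\,\Pi_{j',\lambda'}=O(\delta)$. The statement with $\Pi^*_{j',\lambda'}$ is proved in the same way.

If $\lambda\neq\lambda'$, then $\Pi_{j,\lambda}(\K_j(\lambda)-\K_j(\lambda'))\Pi_{j,\lambda'}=0$. Together with \eqref{residue}, this gives
$$\Pi_{j,\lambda}T_j\Pi_{j,\lambda'}=\one_{\lambda=\lambda'}\Pi_{j,\lambda}+O(\delta^2),$$
and \eqref{que1} follows. For \eqref{que2}, write $\Tr(A\Pi_{j,\lambda})=-\Tr(\Pi_{j,\lambda}A\Pi_{j,\lambda}\K_j'(\lambda))$, and note that the error in \eqref{que1} has rank at most $n_j(\lambda)$.
\end{proof}

\section{Convergence of the rescaled eigenvalues}\label{conv}

We can now state the main result. Recall that all but finitely many energies are regular.

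\begin{thm}\label{main}
Let $P$ be a self-adjoint polynomial with matrix coefficients, let $H=P(X)$ in model {\rm(U)} or {\rm(G)}, and let $(\lambda_k)$ be the eigenvalues of $H$, counted with multiplicity. For every regular energy $E$,
$$\sum_k\delta_{N(\lambda_k-E)}\longrightarrow\sum_{j\ \mathrm{active}}d_j\,\Xi_j$$
in law for the vague topology, where the $\Xi_j$ are independent sine processes of intensities $\rho_j(E)$. The joint moments of the integrals of continuous compactly supported functions also converge.
\end{thm}

The limit will be identified by the following result, which is the case $\beta=2$ of the bulk characterization theorem of \cite{BH}. A holomorphic function $\phi$ on the upper half-plane with $\Im\phi\geq0$ is {\it particle-generated} if the measure in its Nevanlinna representation is a locally finite sum of Dirac masses. It is extended to the lower half-plane by $\phi(\bar w)=\overline{\phi(w)}$. From now on, the letter $w$ denotes a complex number.

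\begin{thm*}[Bourgade and Huang]
Let $\phi$ be a random particle-generated function whose values have moments of all orders. Suppose that for all $p\geq1$ and $w_1,\dots,w_p\notin\RR$,
\begin{equation}\label{BH}
\E\Big[(\phi(w_1)^2+1)\prod_{a=2}^p\phi(w_a)+\sum_{a=2}^p\partial_{w_a}\frac{\phi(w_1)-\phi(w_a)}{w_1-w_a}\prod_{b\neq1,a}\phi(w_b)\Big]=0.
\end{equation}
Then the poles of $\phi$ form a sine process of intensity $1/\pi$.
\end{thm*}

Our starting point is the Schwinger--Dyson equation of one factor. Let $(V_\alpha)$ be an orthonormal basis of the hermitian $N\times N$ matrices, so that
\begin{equation}\label{magic}
\sum_\alpha V_\alpha YV_\alpha=\Tr Y,\qquad\sum_\alpha\Tr(V_\alpha Y)\Tr(V_\alpha Y')=\Tr(YY').
\end{equation}
Let $\partial_{k\alpha}$ be the derivative along $X_k\mapsto e^{itV_\alpha}X_k$ in (U), and along $X_k\mapsto X_k+tV_\alpha$ in (G). We write $\nabla F\cdot\nabla F'=\sum\partial_{k\alpha}F\,\partial_{k\alpha}F'$. Let $\mathcal L=\sum\partial_{k\alpha}^2$ in (U), and $\mathcal L=\sum(\partial_{k\alpha}^2-N\Tr(V_\alpha X_k)\partial_{k\alpha})$ in (G).

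The derivative of any polynomial is a finite sum $\sum_bA_bV_\alpha B_b$, where the $A_b$ are columns and the $B_b$ are rows of polynomials. For an active $j$, we write
$$\partial_{k\alpha}\K_j(z)=\sum_{b\in\mathcal B_{j,k}}A_bV_\alpha B_b.$$
Here $A_b$ and $B_b$ have degree at most one and are holomorphic in $z$. The notation $b\sim b'$ means that the two indices correspond to the same $k$. For $z\notin\RR$ with $|z-E|\leq\eta_1$, put
$$f_j(z)=\log\det\K_j(z),\qquad G_{j,A}(z)=\frac1N\Tr(AR_j(z)),\qquad G_j(z)=\frac1N\sum_{\lambda\in I}\frac{n_j(\lambda)}{\lambda-z}.$$
Only the derivatives of $f_j$ will be used, so the branch of the logarithm is irrelevant. Since $\K_j$ has degree one, \eqref{magic} gives
$$Q_j(z):=-\frac1{N^2}\mathcal Lf_j(z)=\sum_{b\sim b'}G_{j,A_bB_{b'}}(z)\,G_{j,A_{b'}B_b}(z)+G_{j,A_0}(z),$$
where $A_0=-N^{-1}\mathcal L\K_j(z)$ is a polynomial which does not depend on $N$. Integration by parts yields
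\begin{equation}\label{SD}
\E[F\,Q_j(z)]=N^{-2}\,\E[\nabla F\cdot\nabla f_j(z)]
\end{equation}
for every smooth function $F$ of $X$ which has polynomial growth together with its gradient.

The polynomials which occur below lie in a fixed finite-dimensional space, so Proposition \ref{QUE} applies to them uniformly. For $|\Im z|\geq c/N$, all the quantities considered are bounded by powers of $N$ and of $1+\max\|X_k\|$. The complement of an overwhelming event therefore contributes a negligible amount to every expectation.

The leading coefficient of the scalar loop equation will be
$$\kappa_j=\sum_{b\sim b'}\omega_j(A_bB_{b'})\,\omega_j(A_{b'}B_b),$$
evaluated at $z=E$.

\begin{prop}\label{kappa}
For every active $j$, one has $\kappa_j>0$.
\end{prop}

\begin{proof}
Since $\rho_j(E)>0$, we can choose realizations of $X$, with $N\to\infty$, for which Proposition \ref{QUE} holds, and eigenvalues $\lambda\to E$ with $n:=n_j(\lambda)\geq1$. The number of distinct eigenvalues of $H$ is maximal outside a proper analytic set, and we choose $X$ outside this set. Near $X$, the eigenvalue $\lambda$ is then smooth, and its multiplicity and $n$ are constant.

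Taking the residue of $\nabla f_j$ at $\lambda$ gives $n\nabla\lambda=\Tr(\Pi_{j,\lambda}\nabla\K_j(\lambda))$, where on the right the gradient acts on $X$ only. By \eqref{magic} and Proposition \ref{QUE},
$$n^2|\nabla\lambda|^2=\sum_{b\sim b'}\Tr(\Pi_{j,\lambda}A_bB_{b'}\Pi_{j,\lambda}A_{b'}B_b)=n(\kappa_j+o(1)).$$
So $\kappa_j\geq0$, and if $\kappa_j=0$, then $|\nabla\lambda|\to0$.

For a unit eigenvector $\psi$, we have $\nabla\lambda=\langle\psi,\nabla H\,\psi\rangle$. By \eqref{magic}, the norm of this gradient depends only on the inner products of the vectors $A(X)\psi$ with $\deg A\leq\deg P$. Proposition \ref{model} thus gives bounded real points of size at most $n_0$, with the same eigenvalue and the same norm of the gradient. If $\kappa_j=0$, a limit point of these data is a critical point of $\langle\psi,P(X)\psi\rangle$ with value $E$. This contradicts the regularity of $E$.
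\end{proof}

Let $h_j$ be the principal value of $\int_I\rho_j(y)(y-E)^{-1}dy$, which is real. By \eqref{limit}, there are numbers $h_{j,A}$, linear in $A$, such that
\begin{equation}\label{boundary}
\tau(AR_j(E\pm i0))=h_{j,A}\pm i\pi\rho_j(E)\,\omega_j(A).
\end{equation}
Finally, let
$$Y=1+\sup_{t\geq1/N}\frac{\#\{k:|\lambda_k-E|\leq t\}}{Nt}.$$
From now on, $o(1)$ denotes a random variable which tends to zero in $L^q$ for every finite $q$.

\begin{prop}\label{closure}
The variables $Y$ and $G_j(E+i/N)$, for $j$ active, are bounded in every $L^q$. If $z=E+w/N$ with $w\notin\RR$ fixed, then
\begin{align}
G_{j,A}(z)&=h_{j,A}+\omega_j(A)(G_j(z)-h_j)+o(1),\label{scalar}\\
Q_j(z)&=\kappa_j\big((G_j(z)-h_j)^2+\pi^2\rho_j(E)^2\big)+o(1).\label{quadratic}
\end{align}
\end{prop}

\begin{proof}
Put $\Delta_{j,A}=G_{j,A}-\omega_j(A)G_j$, and let $\eta_0>0$ be small and independent of $N$. Let $z$ be $E+w/N$, or one of the points $z_l=E+i2^l/N$ with $l\geq0$ and $2^l/N\leq\eta_0$. By \eqref{split} and \eqref{que2}, on an overwhelming event,
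$$|\Delta_{j,A}(z)-\Delta_{j,A}(E+i\eta_0)|\leq C\eta_0+\frac CN\sum_k\frac{\eta_0\,(N^{-1/12}+|\lambda_k-E|^{1/2})}{(|\lambda_k-E|+1/N)(|\lambda_k-E|+\eta_0)}.$$
Summing over dyadic shells around $E$, we get, for $N$ large enough,
\begin{equation}\label{Delta}
|\Delta_{j,A}(z)-\Delta_{j,A}(E+i\eta_0)|\leq CY(N^{-1/12}\log N+\sqrt{\eta_0})\leq CY\sqrt{\eta_0},
\end{equation}
where $C$ does not depend on $\eta_0$.

We first prove the moment bounds. Let $W=1+\max_{j,l}|Q_j(z_l)|$ and $\mathcal E=Y\sqrt{\eta_0}+1/\eta_0$. By \eqref{Delta}, $G_{j,A}=\omega_j(A)G_j+O(\mathcal E)$ at each $z_l$, so that
$$Q_j=(\kappa_j+O(\eta_0))\,G_j^2+O\big((|G_j|+\mathcal E)\mathcal E\big).$$
Since $\kappa_j>0$, this implies $|G_j(z_l)|\leq C(\sqrt W+\mathcal E)$. On the other hand, Proposition \ref{inactive} gives $Y\leq C\max_{j,l}\Im G_j(z_l)+C/\eta_0$. We fix $\eta_0$ so small that the term $Y\sqrt{\eta_0}$ can be absorbed, and we obtain
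\begin{equation}\label{apriori}
Y+|G_j(z_l)|+|G_{j,A}(z_l)|\leq C\sqrt W.
\end{equation}

At $z_l=E+i\eta$, formula \eqref{form} gives $\|R_j\|\leq C/\eta$ and $\|R_j\|_{\HS}^2\leq CNY/\eta$. By \eqref{magic},
$$|\nabla f_j|\leq C\|R_j\|_{\HS},\qquad|\nabla G_{j,A}|\leq\frac{C}{N\eta}\|R_j\|_{\HS}.$$
With \eqref{apriori}, this yields $N^{-2}|\nabla Q_j|\,|\nabla f_j|\leq C4^{-l}W$. We take $F=Q_j^{q-1}\overline{Q_j}^{\,q}$ in \eqref{SD}, and we get
$$\E|Q_j(z_l)|^{2q}\leq C_q4^{-l}\,\E[W^{2q-1}].$$
Summing over $j$ and $l$ gives $\E[W^{2q}]\leq C_q\E[W^{2q-1}]$. By H\"older's inequality, all the moments of $W$ are bounded, and \eqref{apriori} proves the first assertion. The moments of $G_j(E+w/N)$ are also bounded, since $|G_j(E+w/N)-G_j(E+i/N)|\leq CY$, locally uniformly in $w\notin\RR$.

When $N\to\infty$, the variable $\Delta_{j,A}(E+i\eta_0)$ converges to a constant. By \eqref{boundary}, this constant tends to $h_{j,A}-\omega_j(A)h_j$ as $\eta_0\to0$. Hence \eqref{scalar} follows from \eqref{Delta}.

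Let $\mathsf q(y)$ be obtained from the expression of $Q_j$ by taking the coefficients at $E$ and replacing each $G_{j,A}$ by $h_{j,A}+y\,\omega_j(A)$. This is a quadratic polynomial with leading coefficient $\kappa_j$, and $Q_j(z)=\mathsf q(G_j(z)-h_j)+o(1)$. In \eqref{SD}, take $F=1$ and $z=E\pm i\eta$. Let $N\to\infty$ and then $\eta\to0$. By \eqref{boundary}, we find $\mathsf q(\pm i\pi\rho_j(E))=0$, which proves \eqref{quadratic}.
\end{proof}

The same constant $\kappa_j$ appears on the right side of \eqref{SD}, and the different factors decouple there.

\begin{prop}\label{gradient}
Let $j,j'$ be active, and let $z=E+w/N$ and $z'=E+w'/N$, with $w,w'\notin\RR$ fixed. Then
$$\frac1{N^2}\nabla f_j(z)\cdot\nabla G_{j',T_{j'}}(z')=-\one_{j=j'}\,\frac{\kappa_j}{N^3}\sum_{\lambda\in I}\frac{n_j(\lambda)}{(\lambda-z)(\lambda-z')^2}+o(1).$$
If $j\neq j'$, the left side is still $o(1)$ when $G_{j',T_{j'}}(z')$ is replaced by its complex conjugate.
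\end{prop}

\begin{proof}
The matrices $R_j(z)$ and $R_{j'}(z')$ have operator norm $O(N)$ and Hilbert--Schmidt norm $O(N\sqrt Y)$. The term in which $T_{j'}$ is differentiated is therefore $O(Y/N)$. By \eqref{magic}, the remaining term is
$$-\frac1{N^3}\sum_{b\sim b'}\Tr\big(R_j(z)\,A_bB_{b'}\,R_{j'}(z')\,T_{j'}\,R_{j'}(z')\,A_{b'}B_b\big),$$
where $b$ refers to $(j,z)$ and $b'$ to $(j',z')$.

Fix $t\geq1$, and replace each of the three inverses by the sum of its polar parts at the eigenvalues with $|\lambda-E|\leq t/N$. By \eqref{split}, these sums satisfy the same two bounds, and the discarded parts have Hilbert--Schmidt norm $O(N\sqrt{Y/t}+\sqrt N)$. The resulting error is $O(Y/\sqrt t)+o(1)$.

At most $tY$ eigenvalues remain, and Proposition \ref{QUE} applies to them with $\delta\to0$. Up to $o(1)$, only the terms with $j=j'$ and three equal eigenvalues survive, and each of them contributes $\kappa_jn_j(\lambda)$ in the numerator. The eigenvalues with $|\lambda-E|>t/N$ contribute $O(Y/t^2)$ to the sum in the statement. Letting $t\to\infty$ proves the first assertion. For the conjugate, one argues in the same way with $\Pi_{j',\lambda'}^*$ in place of $\Pi_{j',\lambda'}$.
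\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For an active $j$, write $\rho_j=\rho_j(E)$ and $z=E+w/(\pi\rho_jN)$, and put
$$\phi_j^N(w)=\frac{G_j(z)-h_j}{\pi\rho_j}=\sum_{\lambda\in I}\frac{n_j(\lambda)}{\pi\rho_jN(\lambda-E)-w}-\frac{h_j}{\pi\rho_j}.$$
These functions are particle-generated. By Proposition \ref{closure}, their suprema on compact subsets of $\CC\setminus\RR$ have bounded moments. Let $(\phi_j)$ be a joint subsequential limit in law. Locally uniform convergence implies vague convergence of the Nevanlinna measures. So each $\phi_j$ is particle-generated, and its poles are the limit of those of $\phi^N_j$.

By \eqref{scalar}, $\phi_j^N(w)$ differs by $o(1)$ from
$$\tilde\phi^N_j(w)=\frac{G_{j,T_j}(z)-h_{j,T_j}}{\pi\rho_j},$$
which is a smooth function of $X$. Fix $j$. Let $F_0$ be a positive smooth function, bounded with bounded derivatives, of finitely many values of the $\tilde\phi^N_{j'}$ with $j'\neq j$. Apply \eqref{SD} at the point $z$ corresponding to $w_1$, with
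$$F=F_0\prod_{a=2}^p\tilde\phi_j^N(w_a).$$
By \eqref{quadratic}, $Q_j(z)=\kappa_j\pi^2\rho_j^2\,(\phi^N_j(w_1)^2+1)+o(1)$. By Proposition \ref{gradient}, the derivative of $F_0$ contributes $o(1)$, and
$$\frac1{N^2}\nabla f_j(z)\cdot\nabla\tilde\phi_j^N(w_a)=-\kappa_j\pi^2\rho_j^2\,\partial_{w_a}\frac{\phi_j^N(w_1)-\phi_j^N(w_a)}{w_1-w_a}+o(1).$$
We divide by $\kappa_j\pi^2\rho_j^2>0$ and pass to the limit. It follows that $\phi_j$ satisfies \eqref{BH} under the probability measure with density $F_0/\E[F_0]$.

Under each of these measures, the poles of $\phi_j$ form a sine process of intensity $1/\pi$. Since $F_0$ is arbitrary, they have this law and are independent of $(\phi_{j'})_{j'\neq j}$. This holds for each $j$, so the processes of poles are independent, and their joint law does not depend on the subsequence.

Undoing the scaling by $\pi\rho_j$, and using \eqref{product} and Proposition \ref{inactive}, we obtain the convergence in law. The moments converge because those of $Y$ are bounded.
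\end{proof}

The number of sine processes and their multiplicities are governed by algebra, and they can be found in many cases.

\begin{prop}\label{single}
Let $E$ be a regular energy in the spectrum of $P(x)$. The limit in Theorem \ref{main} is a single sine process, of intensity $\rho(E)>0$ and multiplicity one, in each of the following cases.
\begin{enumerate}
\item For infinitely many $n$, $\det(P(X)-E)$ is irreducible in the ring of regular functions on the complex points of size $n$.
\item The model is {\rm(G)}, $P$ is scalar and not of the form $f(Q)$ with $Q$ a noncommutative polynomial and $f$ a polynomial of degree at least two, and $E$ avoids a further finite set.
\item The model is {\rm(U)}, and $H$ is the adjacency matrix of a finite connected graph of minimal degree at least three, twisted by one independent Haar matrix on each edge. Loops and multiple edges are allowed.
\end{enumerate}
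Moreover, for every nonconstant scalar $P$, in both models, $d_j=1$ for all active $j$.
\end{prop}

\begin{proof}
There is an active index, since otherwise $\rho$ would vanish near $E$.

If $j$ is active, the random matrices provide unit vectors $v$ with $\K_j(E)v\to0$. By Proposition \ref{model} and compactness, $\det\K_j(E)$ vanishes at some real point. Taking direct sums, it vanishes somewhere in every large dimension, so it is not a unit. In case (1), formula \eqref{product} then forces $\sum_{j\ \mathrm{active}}d_j=1$.

In case (2), Vol\v{c}i\v{c}'s free Bertini theorem \cite{Vol} states that $P-E$ is irreducible in the free algebra for all but finitely many $E$. By \cite{HKV}, an irreducible noncommutative polynomial with nonzero constant term has an irreducible determinant in all large dimensions. So we are in case (1).

In case (3), $S$ is the set of oriented edges, $L=P$, and $a_s$ is the matrix unit which sends the origin of $s$ to its end. The operator $L(x)$ acts on a forest, and no two vertices above the same word are in the same component. So the invertible matrices $\gamma_s(E)$ are diagonal. Each $K_s(E)$ therefore has a one-dimensional range $\CC\xi_s$, and $K_t(E)\xi_s\neq0$ exactly when $t$ follows $s$ without backtracking. The non-backtracking walk is irreducible. Hence an invariant subspace is either annihilated by all the $K_s(E)$ or contains all their ranges. It follows that $K(E)$ has only one nonzero composition factor. A zero factor has $\det\K_j(E)=1$, so it is not active.

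For the last assertion, Bre\v{s}ar and Vol\v{c}i\v{c} \cite{BV} proved that for every large $n$, a nonconstant noncommutative rational function takes a value with $n$ distinct eigenvalues on $n\times n$ matrices. The real points are Zariski dense. So $H$ has almost surely a simple spectrum for large $N$, which excludes $d_j\geq2$ for an active $j$.
\end{proof}

\begin{rem}
For a $(q+1)$-regular graph in case (3), $\det(1-uH+qu^2)$ is the inverse of the Artin--Ihara $L$-function of a Haar random representation, up to a power of $1-u^2$. Its zeros on the critical circle $|u|=q^{-1/2}$ therefore have, away from finitely many points, the local statistics conjectured for the zeros of the Riemann zeta function.

Some exceptional energies are unavoidable in Theorem \ref{main}. They include the edges of the spectrum, the atoms, and points of symmetry such as $E=0$ for $X_1\oplus(-X_1)$. The statistics at these energies are not treated here, and neither are orthogonal, symplectic or general Wigner matrices.
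\end{rem}

\end{document}
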